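\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\bG}{\mathbf G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\tC}{\widetilde C}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Ex}{\mathrm{Ex}}

\title[Totally geodesic subvarieties of the Prym locus]{A uniform bound for totally geodesic subvarieties of the Prym locus}
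\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study totally geodesic subvarieties of $\cA_p$ that are generically contained in the Prym locus. We prove that if the monodromy group is $\Q$-simple, or if the general member is simple, then the dimension is bounded by a constant independent of $p$. For $p\ge 10$ and away from tetragonal curves the bound is $10$, and it is $5$ for ball quotients. The proof uses adjoint forms, the singularities of the Prym theta divisor, unitary representations and the Ax--Schanuel theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the position of the Prym locus in the moduli space $\cA_p$ of principally polarized abelian varieties, endowed with the Siegel metric. By the Prym locus we mean the set of Prym varieties of connected \'etale double covers $\tC\to C$, with $C$ smooth of genus $g=p+1$. A subvariety is \emph{generically contained} in it if its general point belongs to it.

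The model is the Coleman--Oort conjecture: in large genus, no positive-dimensional special subvariety is generically contained in the Jacobian locus. A proof for genus at least $1000$ appears in a recent preprint of Chen \cite{Ch}. The corresponding question for Prym varieties was raised in \cite{CFGP}. Special subvarieties are totally geodesic, and this is a main reason for studying the second fundamental form of the Prym locus and of its subloci. Our starting point was the study of the locus of cubic threefolds by Colombo, Frediani, Naranjo and Pirola \cite{CFNP}; see \cite{Hb} for special subvarieties of that locus.

The answer cannot be the same as for Jacobians. Every product of two hyperelliptic Jacobians is a Prym variety \cite{Mu}, so for each $p\ge 3$ the Prym locus generically contains a totally geodesic threefold $\cA_2\times\{\mathrm{pt}\}$. What one can ask is whether the dimension stays bounded as $p$ grows. Using the second fundamental form, Colombo and Frediani \cite{CF} obtained a bound that is linear in $p$.

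Let $Z\subset\cA_p$ be a totally geodesic subvariety and let $\bG\subset \mathrm{Sp}_{2p}$ be its connected algebraic monodromy group. We call $Z$ \emph{primitive} if every $\Q$-simple factor of $\bG$ has the same invariants in $\Q^{2p}$ as $\bG$. This holds if $\bG$ is $\Q$-simple, that is, if $Z$ is not a product up to finite covers. It also holds if the general member of $Z$ is simple. A fixed part of any dimension is allowed.

We prove the following statement (Theorem~\ref{main}).

\begin{thm}\label{intro}
Let $Z\subset \cA_p$ be a primitive totally geodesic subvariety generically contained in the Prym locus.
\begin{enumerate}
\item For every $p$, we have $\dim Z\le 210$.
\item Assume that $p\ge10$ and that the general point of $Z$ is the Prym variety of a double cover of a curve with no $g^1_4$. Then $\dim Z\le 10$, and $\dim Z\le 5$ if $Z$ is a ball quotient.
\end{enumerate}
\end{thm}

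With the Andr\'e--Oort theorem, this gives a statement of Coleman's type.

\begin{cor}\label{cm}
For every $p$, the Zariski closure in $\cA_p$ of the set of simple Prym varieties with complex multiplication has dimension at most $210$.
\end{cor}

Up to a finite cover, an arbitrary totally geodesic subvariety is a product of subvarieties with $\Q$-simple monodromy. Theorem~\ref{intro} applies to each factor through a general point. We do not bound the number of these factors, and we do not expect the constants to be optimal. The theorem says nothing in small dimension, in particular about cubic threefolds.

In place of the second fundamental form, the proof uses an adjoint form in the sense of Collino and Pirola \cite{CP}, in the two-parameter version of Pirola and Rizzi \cite{PR}. Three anti-invariant differentials on $\tC$ that remain holomorphic in two tangent directions of $Z$ have a Jacobian determinant, and this is again an anti-invariant differential. We show that it is both non-zero and zero when $Z$ is large.

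The non-vanishing follows from Gao's Ax--Schanuel theorem \cite{Ga1}, by an argument modelled on his study of the Betti map \cite{Ga2}. For the vanishing, we want to regard the adjoint form as a square-integrable automorphic form on $Z$, whose weight is then excluded by unitarity. The difficulty is that the curves are only defined over a cover of $Z$ whose degree and ramification we do not control, and the adjoint form may have poles along the ramification. Ramification is also the obstacle in Hain's approach to the Jacobian case \cite{Ha}.

The main new step removes this difficulty. The adjoint form depends only on one Beauville component of the Abel--Prym curve in the Chow group. We prove that if $C$ is not tetragonal, this component can be read from the singular locus of the theta divisor (Theorem~\ref{intrinsic}). Hence the adjoint form descends to $Z$. For tetragonal curves we use instead traces of holomorphic forms, as in the work of Alzati and Pirola \cite{AP} and of Voisin \cite{Vo} on gonality.

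The sections are arranged as follows. In Section~\ref{s2} we fix the notation and recall Satake's classification. In Section~\ref{s3} we prove the non-vanishing (Proposition~\ref{nondeg}). Section~\ref{s4} treats tetragonal curves, and Section~\ref{s5} the singular locus of the theta divisor. In Section~\ref{s6} we show that the adjoint form is automorphic and deduce two obstructions. In Section~\ref{s7} we prove the main theorem.

\section{Notation and preliminaries}\label{s2}

We work over $\C$. Chow groups have rational coefficients.

\subsection*{Totally geodesic subvarieties}
We refer to \cite{Mo}. The group $\bG$ is semisimple and has no compact $\Q$-factor. Put $G=\bG(\R)^+$. We replace $Z$ by a smooth finite cover $\Gamma\backslash D$, where $D=G/K$ and $\Gamma$ is a torsion-free arithmetic lattice, and we put $n=\dim Z$. Let $\cP\to Z$ be the universal abelian scheme and $\cP'$ its quotient by the fixed part.

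Let $H_\C=E\oplus\overline E$ be the first cohomology of the fibre over the base point, with $E=H^{1,0}$. Let $H'\subset H$ and $E'\subset E$ be the subspaces coming from $\cP'$. Thus $Z$ is primitive if and only if no $\Q$-simple factor of $\bG$ has a non-zero invariant in $H'$.

We have $\mathfrak g_\C=\mathfrak k_\C\oplus T\oplus\overline T$, where the tangent space $T$ acts by symmetric maps $E\to\overline E$. Fix a Cartan subalgebra of $\mathfrak k$. By a \emph{root} we always mean a weight $\gamma$ of $T$. We normalize the root vector $v_\gamma$ so that $h_\gamma=[v_\gamma,\overline v_\gamma]$ is the coroot. Since $v_\gamma^2=0$ on $H_\C$, the eigenvalues of $h_\gamma$ are $0,-1$ on $E$ and $0,1$ on $\overline E$. On $E$, the operators $h_\gamma$ and $v_\gamma$ have the same kernel. Since $T$ is abelian, $\gamma'(h_\gamma)\ge0$ for any two roots.

\subsection*{Satake's classification}
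Write $D=D_1\times\dots\times D_m$, where $D_a$ corresponds to a non-compact simple factor $G_a$ of $G$. By \cite{Sa}, at most one $G_a$ acts non-trivially on each irreducible constituent of $H_\C$. Let $E_a\subset E'$ be the $(1,0)$ part of the sum of the constituents on which $G_a$ acts non-trivially, and put $r_a=\dim E_a$. The roots of the other factors kill $E_a$, while each weight vector of $E_a$ is moved by some root of $D_a$. For every set $I$ of indices,
\begin{equation}\label{siegel}
\sum_{a\in I}\dim D_a\le \frac{r(r+1)}2,\qquad\text{where } r=\sum_{a\in I}r_a .
\end{equation}
If $\bG$ is $\Q$-simple, all the $r_a$ are equal, by Galois conjugation. Up to isogeny, $G_a$ is one of the following groups \cite{Sa}.
\begin{enumerate}
\item $\mathrm{Sp}(2k,\R)$. The roots are $\epsilon_i+\epsilon_j$ with $i\le j\le k$, and $E_a$ contains the weights $-\epsilon_i$.
\item $\mathrm{SO}^*(2k)$ with $k\ge5$. The same holds with $i<j$.
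\item $\mathrm{SU}(k,l)$ with $2\le k\le l$. The roots are $\epsilon_i+\epsilon'_j$ with $i\le k$, $j\le l$, and $E_a$ contains the weights $-\epsilon_i$ and $-\epsilon'_j$.
\item $\mathrm{SO}(2,k)$. There are $k$ roots, among them $\epsilon_0\pm\epsilon_j$ for $1\le j\le \lfloor k/2\rfloor$. The space $E_a$ contains all the weights $\frac12(-\epsilon_0\pm\epsilon_1\pm\dots\pm\epsilon_{\lfloor k/2\rfloor})$ whose number of plus signs has a given parity.
\item $\mathrm{SU}(k,1)$, so that $D_a$ is the $k$-ball. The standard representation has a basis $b_0,\dots,b_k$ in which the root vector $v_j$ sends $b_j$ to $b_0$ and kills the other basis vectors $(1\le j\le k)$. The non-trivial constituents of $H_\C$ are exterior powers $\Lambda^s$ of it, and $\Lambda^s$ contributes $\Lambda^s\langle b_1,\dots,b_k\rangle$ to $E_a$. By duality, $\Lambda^s$ occurs if and only if $\Lambda^{k+1-s}$ does.
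\end{enumerate}

\subsection*{Prym theory}
Let $\pi\colon\tC\to C$ be a connected \'etale double cover with involution $\sigma$, and let $(P,\Xi)$ be its Prym variety. Choose a point $\varepsilon$ of order two in the second component of $\ker\Nm$. The Abel--Prym map
\[
u\colon\tC\longrightarrow P,\qquad u(x)=x-\sigma x+\varepsilon,
\]
satisfies $u\circ\sigma=-u$. It identifies $H^1(P,\C)$ with the anti-invariant part of $H^1(\tC,\C)$.

Assume that $Z$ is generically contained in the Prym locus. Then there are a dense open set $Z^\circ\subset Z$, a connected finite \'etale Galois cover $B\to Z^\circ$, and a smooth family $f\colon\cX\to B$ of curves $\tC$ with an Abel--Prym map $u\colon \cX\to\cP_B$. We are free to shrink $Z^\circ$ and to enlarge the cover. We identify small open sets of $B$ with open sets of $D$.

\subsection*{Cycles on abelian varieties}
We use the decomposition $\CH^k(P)=\bigoplus_s\CH^k_{(s)}(P)$ of Beauville \cite{Be}, in which $[N]^*$ acts on $\CH^k_{(s)}$ as $N^{2k-s}$. It is compatible with products, and translations by torsion points act trivially. On one-cycles of index $s$, the map $[N]_*$ acts as $N^{2+s}$. The Fourier transform $\mathcal F$ gives isomorphisms $\CH^{p-1}_{(s)}\cong\CH^{s+1}_{(s)}$. Let $\xi$ be the class of a symmetric theta divisor. By K\"unnemann's hard Lefschetz theorem \cite{Ku},
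\begin{equation}\label{HL}
\xi^{p-4}\colon \CH^3_{(2)}(P)\longrightarrow \CH^{p-1}_{(2)}(P)\quad\text{is an isomorphism.}
\end{equation}

\section{Differentials with constant periods}\label{s3}

A pair of subspaces $T_0\subset T$, $V\subset E'$ is \emph{admissible} if $T_0$ kills $V$. Using $G$, we can transport such a pair to any point $o\in B$.

In Harish-Chandra coordinates centred at $o$, a point $t\in T$ near zero corresponds to the Hodge structure whose $(1,0)$ part is the graph of $t\colon E\to\overline E$. Let $\Delta\subset B$ be a small ball in $T_0$ in these coordinates. The classes in $V$ remain of type $(1,0)$ along $\Delta$. Integrating them along the fibres gives a multivalued holomorphic map $z_V\colon\cP_\Delta\to V^*$ with constant periods, which factors through $\cP'_\Delta$. Therefore
\[
\Theta=u^*dz_V
\]
is a holomorphic one-form on $\cX_\Delta$ with values in $V^*$, and $\sigma^*\Theta=-\Theta$.

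\begin{prop}\label{nondeg}
Assume that $Z$ is primitive and that $o$ is Hodge generic. If $\dim V=\dim T_0+1$, then $\Theta$ has rank $\dim V$ at a general point of $\cX_\Delta$.
\end{prop}

We use the following results of Gao \cite{Ga1,Ga2}. Let $\mathbf u\colon\C^q\times\mathfrak H_q\to\mathfrak A$ be the uniformization of the universal abelian variety with a given polarization type and level. Let $F$ be an irreducible analytic germ in $\C^q\times\mathfrak H_q$, and let $Y$ be the smallest bi-algebraic subvariety of $\mathfrak A$ containing $\mathbf u(F)$. Then
\begin{equation}\label{AS}
\dim F^{\rm Zar}+\dim\mathbf u(F)^{\rm Zar}\ge\dim F+\dim Y.
\end{equation}
Moreover, the image $Z'$ of $Y$ in the moduli space is totally geodesic. After a finite base change, $Y$ is the translate of an abelian subscheme of $\mathfrak A|_{Z'}$ by a torsion section and by a constant section of the fixed part.

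\begin{proof}[Proof of Proposition~\ref{nondeg}]
We apply these results to $\cP'$, of relative dimension $q$. Let $u'$ be the composite of $u$ with the projection to $\cP'$. The curve $u'(\cX_o)$ lies in no translate of a proper abelian subvariety. So we can choose $x\in\cX_o$ such that $u'(x)$ lies in none of the countably many torsion translates of proper abelian subvarieties of $\cP'_o$.

Suppose that $\Theta$ has rank smaller than $\dim V=\dim\cX_\Delta$ everywhere. Then the fibre of $z_V\circ u$ through $x$ contains the germ of a curve. Let $F$ be a lift of its image under $u'$. It is one-dimensional because $u'$ has finite fibres. It is contained in the set where the period point lies in $\Delta$ and $z_V$ is constant. This set is open in an algebraic set of dimension $\dim T_0+q-\dim V=q-1$. Hence $\dim F^{\rm Zar}\le q-1$.

Let $Y$ and $Z'$ be as above. We regard $Z'$ as a subvariety of $Z$. It has positive dimension, because the forms in $V$ do not vanish on $\cX_o$. The germ $\mathbf u(F)$ lies on a family of curves over $Z'$, so $\dim\mathbf u(F)^{\rm Zar}\le\dim Z'+1$. By \eqref{AS},
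\[
\dim Y\le\dim Z'+q-1 .
\]
Since $Z'$ contains a Hodge generic point of $Z$, Andr\'e's normality theorem \cite{An} shows that its connected monodromy group is a non-trivial normal $\Q$-subgroup of $\bG$. As $Z$ is primitive, $\cP'|_{Z'}$ has no fixed part. So the fibre of $Y$ over $o$ is a finite union of torsion translates of a proper abelian subvariety. It contains $u'(x)$, against the choice of $x$.
\end{proof}

\section{Tetragonal curves}\label{s4}

In this section we assume that the general curve $C$ of the family has a $g^1_4$, possibly with base points. After changing $B$, there is a finite $B$-morphism $\psi\colon\cX\to\PP^1\times B$ of degree $d\le 8$.

\begin{prop}\label{gonal}
For every admissible pair, the form $\Theta$ has rank at most $2d-2\le14$ at every point of $\cX_\Delta$.
\end{prop}

\begin{proof}
We regard $\Theta$ as an element of degree one of the commutative algebra $\bigoplus_j\Lambda^jV^*\otimes\Omega^j$. The traces of its powers under $\psi$ are holomorphic forms on $\PP^1\times\Delta$, so they are pulled back from $\Delta$. By Newton's identities, the same holds for the elementary symmetric functions $c_1,\dots,c_d$ of the values of $\Theta$ on the fibres of $\psi$. On $\cX_\Delta$ we have
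\[
\Theta^d-c_1\Theta^{d-1}+\dots+(-1)^dc_d=0.
\]
Let $(x,y)$ be a general point of $\cX_\Delta\times_\Delta\cX_\Delta$, and let $y_1,\dots,y_d$ be the points of the fibre of $\psi$ through $y$, viewed as local functions of $y$. Since the $c_j$ come from $\Delta$, we obtain near $(x,y)$
\begin{equation}\label{product}
\prod_{i=1}^d\bigl(\Theta(x)-\Theta(y_i)\bigr)=0.
\end{equation}

At a point, an element of degree one and rank $\rho$ is a bivector of rank $2\rho$ in the exterior algebra of $V^*\oplus\Omega^1$. By the linear algebra form of the hard Lefschetz theorem, multiplication by it is injective in exterior degrees smaller than $\rho$. A product of at most $d-1$ factors has exterior degree at most $2d-2$. Hence some factor in \eqref{product} has rank at most $2d-2$.

It follows that the closed analytic set where $\Theta(x)-\Theta(y)$ has rank at most $2d-2$ surjects onto $\cX_\Delta\times\PP^1$ under $\mathrm{id}\times\psi$. So it is the whole connected manifold $\cX_\Delta\times_\Delta\cX_\Delta$. On the graph of $\sigma$, the form $\Theta(x)-\Theta(y)$ restricts to $2\Theta$.
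\end{proof}

\begin{cor}\label{210}
If $Z$ is primitive, then $\dim Z\le210$.
\end{cor}

\begin{proof}
By Propositions~\ref{nondeg} and~\ref{gonal}, there is no admissible pair with $\dim T_0\ge14$ and $\dim V\ge15$. We construct such a pair when $n>210$.

Suppose first that some $D_a$ has dimension greater than $190$.
\begin{enumerate}
\item For $\mathrm{Sp}(2k,\R)$ we have $k\ge20$. Take the $15$ roots with $i,j\le5$ and the weights $-\epsilon_i$ with $i>5$.
\item For $\mathrm{SO}^*(2k)$ we have $k\ge21$. Take the $15$ roots with $i,j\le6$ and the weights $-\epsilon_i$ with $i>6$.
\item For $\mathrm{SU}(k,l)$ with $k\ge4$ we have $k+l\ge28$. Take the $16$ roots with $i,j\le4$ and the weights with index greater than $4$. If $k\le3$, then $l\ge64$. Take $\epsilon_1+\epsilon'_j$ with $j\le14$ and the weights $-\epsilon'_j$ with $j>14$.
\item For $\mathrm{SO}(2,k)$, take $\epsilon_0+\epsilon_j$ with $j\le14$ and the weights in which $\epsilon_1,\dots,\epsilon_{14}$ have a plus sign.
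\item For $\mathrm{SU}(k,1)$, take $v_1,\dots,v_{14}$ and $\Lambda^s\langle b_{15},\dots,b_k\rangle$, where $\Lambda^s$ occurs in $H_\C$ and $s\le(k+1)/2$.
\end{enumerate}

Suppose now that all the factors have dimension at most $190$. We can then write $D=D'\times D''$ with $\dim D'\ge14$ and $\dim D''>105$. Indeed, if a factor has dimension greater than $105$, take it as $D''$. Otherwise take as $D'$ a factor of dimension at least $14$ or, if there is none, a product of factors of total dimension between $14$ and $26$. Let $T_0$ be the tangent space of $D'$ and $V$ the sum of the $E_a$ belonging to $D''$. By \eqref{siegel}, $\dim V\ge15$.
\end{proof}

\section{The Abel--Prym curve and the singularities of the theta divisor}\label{s5}

Throughout this section $C$ has genus $g\ge11$ and has no $g^1_4$. In particular its Clifford index is at least $3$. Our goal is the following.

\begin{thm}\label{intrinsic}
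The component $(u_*[\tC])_{(2)}\in\CH^{p-1}_{(2)}(P)$ depends only on $(P,\Xi)$. In other words, every isomorphism between the principally polarized Prym varieties of two such covers preserves this class.
\end{thm}

We recall the description of $\Xi$ in \cite{Mu}. Let $P^+$ be the variety of line bundles $L$ on $\tC$ with $\Nm L=K_C$ and $h^0(L)$ even. We identify it with $P$ by means of a theta characteristic. Then $\Xi=\{h^0\ge2\}$. Put $W=\{h^0\ge4\}$ and
\[
\Ex=\{L\in P^+\mid L=\pi^*M(R),\ h^0(C,M)\ge2,\ R\ge0\}.
\]
These are closed sets, and $W\subset\Sing\Xi\subset W\cup\Ex$. The next lemma is Mumford's dimension count carried further; compare \cite{De}.

\begin{lem}\label{ex}
The set $\Ex$ has codimension at least $7$ in $P$.
\end{lem}

\begin{proof}
Put $d=\deg M$ and $a=h^0(K_C-2M)$. Since $\pi_*R\in|K_C-2M|$, we have $a\ge1$, and each $M$ accounts for a family of dimension at most $a-1$. We must show that the total dimension is at most $g-8$. As $C$ has no $g^1_4$ and $g\ge11$, Keem's theorem \cite[p.~200]{ACGH} gives $\dim W^1_d(C)\le d-5$ for $5\le d\le g-3$.

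Suppose $a\ge2$. The Clifford index of $2M$ is even and at least $3$, so $h^0(2M)\le d-1$. By Riemann--Roch, $a\le g-d-2$, and hence $d\le g-4$. The dimension is at most $(d-5)+(g-d-3)=g-8$.

Suppose $a=1$. If $d\le g-3$, the dimension is at most $d-5\le g-8$. If $d\ge g-2$, then $K_C-2M$ is effective of degree at most $2$, and the dimension is at most $2$.
\end{proof}

Near a point $L$ with $h^0(L)=k$, the cohomology of the nearby line bundles is computed by a skew $k\times k$ matrix $S$ vanishing at $L$, and $\Pf S$ is an equation of $\Xi$. The differential of $S$ is dual to the Prym--Petri map
\[
\Lambda^2H^0(L)\longrightarrow H^0(K_{\tC})^-,\qquad s\wedge t\longmapsto s\,\sigma^*t-t\,\sigma^*s
\]
(see \cite{Mu,We}). If $s\wedge t\neq 0$ is in the kernel, then $s/t$ is $\sigma$-invariant and $L\in\Ex$. So outside $\Ex$ the kernel contains no non-zero decomposable vector, and the rank is at least $2k-3$. In particular $\{h^0\ge6\}\setminus\Ex$ has codimension at least $9$. Put
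\[
U=P\setminus(\Ex\cup\{h^0\ge6\}).
\]
By Lemma~\ref{ex}, we have $\CH^6(P)=\CH^6(U)$.

The locus $W$ is an orthogonal degeneracy locus of expected codimension $6$ \cite{DP}. Let $[W]^{\rm vir}\in\CH^6(P)$ be its degeneracy class. For a component $Y$ of $\Sing\Xi$ of codimension $6$, let $\mu(Y)$ be the Milnor number of the section of $\Xi$ by a transversal slice at a general point of $Y$.

\begin{lem}\label{virtual}
With $Y$ running over the irreducible components of $\Sing\Xi$, we have
\[
[W]^{\rm vir}=\sum_{\operatorname{codim}Y=6}\frac{\mu(Y)+1}2\,[Y]+\frac{\xi}2\cdot\sum_{\operatorname{codim}Y=5}[Y].
\]
In particular $[W]^{\rm vir}$ depends only on $(P,\Xi)$.
\end{lem}

\begin{proof}
We may work on $U$, where $\Sing\Xi=W$ as sets. Locally $W$ is the zero scheme of the six entries of a skew $4\times4$ matrix $S$. The kernel of the Prym--Petri map is zero or is spanned by an indecomposable vector. Hence the image of $dS$ has dimension $6$ or $5$, and the quadratic form $\Pf$ is non-degenerate on it. After a linear change of the entries,
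\[
\Pf S=x_1^2+\dots+x_5^2+\phi^2,\qquad W=\{x_1=\dots=x_5=\phi=0\}.
\]
Here the $x_i$ are part of a coordinate system, and at the given point $d\phi$ is either independent of the $dx_i$ or zero. Thus each connected component of $W\cap U$ is either a local complete intersection of codimension $6$ or smooth of codimension $5$.

In the first case the contribution is the fundamental cycle of the scheme $W$. On a general slice transversal to $Y$, with coordinates $(x,y)$, the function $\phi(0,y)$ vanishes to order $k$, the multiplicity of $W$ along $Y$. If $k=1$, then $\mu(Y)=1$. If $k\ge2$, the equations $x_i+\phi\,\partial_{x_i}\phi=0$ define a smooth curve on which $x=O(y^{k+1})$. On this curve $\phi\,\partial_y\phi$ vanishes to order $2k-1$. So $\mu(Y)=2k-1$ in both cases.

In the second case the contribution is the first Chern class of the excess line bundle. This bundle is the quotient of the rank six bundle in which $dS$ takes values by the normal bundle of $W$. The Pfaffian is a quadratic form with values in $\mathcal O(\Xi)$, non-degenerate on both. So the square of the excess bundle is the restriction of $\mathcal O(\Xi)$, and its class is $\xi/2$.
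\end{proof}

\begin{proof}[Proof of Theorem~\ref{intrinsic}]
Let $\cL$ be a Poincar\'e bundle on $\tC\times P^+$, normalized so that its norm is the pull-back of $K_C$, and let $\pr$ be the projection to $P^+$. Up to sign, the class $\ell=c_1(\cL)-\frac12K_{\tC}$ is the pull-back by $u\times\mathrm{id}$ of the Poincar\'e class of $P\times P$. Since $u_*[\tC]$ is symmetric, Grothendieck--Riemann--Roch gives
\[
\ch(R\pr_*\cL)=\pr_*(e^\ell)=\mathcal F(u_*[\tC])
\]
(compare \cite{Na}). Put $y_k=-\frac{k!}{2}\ch_k(R\pr_*\cL)$. Then $y_k\in\CH^k_{(k-1)}$, it vanishes for even $k$, and $y_1=\xi$. Hence
\[
c(-R\pr_*\cL)=\exp\Bigl(2\sum_{k\text{ odd}}\frac{y_k}k\Bigr).
\]

The Pfaffian formula for orthogonal degeneracy loci \cite{AF}, first applied to Prym varieties in \cite{DP}, holds in the Chow ring. It says that $[W]^{\rm vir}$ is the Schur $P$-function of the partition $(3,2,1)$ evaluated on $c(-R\pr_*\cL)$. In terms of the power sums $y_k$, this is
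\[
[W]^{\rm vir}=\frac1{45}\bigl(y_1^6-5y_1^3y_3+9y_1y_5-5y_3^2\bigr).
\]
The four terms have Beauville indices $0,2,4,4$. Therefore
\[
\bigl([W]^{\rm vir}\bigr)_{(2)}=-\tfrac19\,\xi^3y_3 .
\]
By Lemma~\ref{virtual}, the left side depends only on $(P,\Xi)$. Since $p\ge7$, the isomorphism \eqref{HL} shows that it determines $y_3$. Finally, $y_3$ is a non-zero multiple of the Fourier transform of $(u_*[\tC])_{(2)}$.
\end{proof}

\section{The adjoint form as an automorphic form}\label{s6}

In this section $Z$ is primitive, $n\ge2$, $p\ge10$, and the general curve $C$ of the family has no $g^1_4$.

Locally on the base, write the fibres of $\cP$ as $\C^p/(\mathbb Z^p+\tau\mathbb Z^p)$, with coordinate $z=z'+\tau z''$ and $z',z''$ real. A form $\omega=c\cdot dz$ on a fibre has a canonical lift $\widehat\omega=c\cdot(dz-d\tau\,z'')$ to a $(1,0)$-form of the total space along that fibre.

Take $t\in B$, tangent vectors $v,v'$ at $t$, and forms $\omega_i=c_i\cdot dz$ for $i=1,2,3$. Put $w=(v\wedge v')\otimes(\omega_1\wedge\omega_2\wedge\omega_3)$. Contracting $u^*(\widehat\omega_1\wedge\widehat\omega_2\wedge\widehat\omega_3)$ with lifts of $v$ and $v'$ gives a $(1,0)$-form $\mathrm{Adj}(w)$ on $\cX_t$. If $v$ and $v'$ kill the $\omega_i$, the terms with $d\tau$ disappear, and in a local coordinate $x$ on the curves
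\begin{equation}\label{adj}
\mathrm{Adj}(w)=\det\bigl(c_i\cdot\partial_xz,\ c_i\cdot\partial_vz,\ c_i\cdot\partial_{v'}z\bigr)_{i=1,2,3}\;dx .
\end{equation}
This is the \emph{adjoint form}. It is holomorphic and anti-invariant, so it is determined by the numbers
\[
\alpha(w\otimes\eta)=\int_{\cX_t}\mathrm{Adj}(w)\wedge u^*\eta,\qquad\eta\in H^{0,1}(\cP_t).
\]

Let $\mathcal W\subset\Lambda^2T\otimes\Lambda^3E$ be the span of the tensors $w$ for which $v,v'$ kill the $\omega_i$. The set of these tensors is stable under $K_\C$. So the homogeneous bundle attached to $\mathcal W$ has local holomorphic frames made of such tensors. By \eqref{adj}, $\alpha$ is a holomorphic section over $B$ of the homogeneous bundle attached to $(\mathcal W\otimes\overline E)^*$.

\begin{thm}\label{automorphic}
The section $\alpha$ descends to $Z^\circ$ and extends to a holomorphic square-integrable section on $Z$.
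\end{thm}

\begin{proof}
Take $w$ as in \eqref{adj}. As in Section~\ref{s3}, there is a two-dimensional ball $\Delta$ tangent to $v,v'$ along which the $\omega_i$ have constant periods. They extend to closed holomorphic forms $dz_i$ on $\cP_\Delta$. Extend $\eta$ to a class in $H^1(\cP_\Delta,\mathcal O)$ and put
\[
\Phi=dz_1\wedge dz_2\wedge dz_3\wedge\eta\in H^1(\cP_\Delta,\Omega^3).
\]
An element $\zeta\in\CH^{p-1}(\cP_B)$ has a cycle class in $H^{p-1}(\cP_\Delta,\Omega^{p-1})$. Multiplying it by $\Phi$ and integrating along the fibres gives a two-form $I(\zeta)\in H^0(\Delta,\Omega^2)$. Up to sign, $\alpha(w\otimes\eta)$ is the value of $I(u_*[\cX])$ on $(v,v')$. Since $[N]^*\Phi=N^4\Phi$, we have $I([N]_*\zeta)=N^4I(\zeta)$. Hence $I(\zeta)$ depends only on the component of index $2$ of $\zeta$.

A deck transformation of $B\to Z^\circ$ carries our family to another family of double covers of non-tetragonal curves, with the same Prym varieties. Apply Theorem~\ref{intrinsic} over an algebraic closure of $\C(Z)$, which is isomorphic to $\C$ as a field. The two families have the same component of index $2$ on the geometric generic fibre. As the coefficients are rational, the same holds over a dense open subset of $B$. So the two families give the same $\alpha$, and $\alpha$ descends.

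Let $\kappa$ be the K\"ahler form of the Siegel metric. Let $\beta=i\sum_j\widehat\omega_j\wedge\overline{\widehat\omega_j}$ be the Betti form of $\cP$, where $(\omega_j)$ is an orthonormal frame of the Hodge bundle. Expanding in orthonormal frames, we find
\[
f_*(u^*\beta^3)\wedge\kappa^{n-2}=\mathrm{const}\cdot\sum_w\|\mathrm{Adj}(w)\|^2_{L^2(\cX_t)}\;\kappa^n,
\]
where the constant is positive and $w$ runs over the induced basis of $\Lambda^2T\otimes\Lambda^3E$. By the Cauchy--Schwarz inequality, and since $\beta$ and $\kappa$ are semipositive,
\[
\int_B|\alpha|^2\kappa^n\le\mathrm{const}\cdot\int_{\cX}u^*(\beta+\kappa)^{n+1}.
\]
A positive combination of $\beta$ and $\kappa$ is the curvature of the invariant metric on a line bundle of Siegel--Jacobi forms. This metric extends to a singular plurisubharmonic metric on a toroidal compactification \cite{BBHJ}. We pull it back to a smooth projective compactification of $\cX$. Non-pluripolar products on a compact K\"ahler manifold have finite mass \cite[Proposition~1.6]{BEGZ}, so the last integral is finite. Finally, a square-integrable holomorphic section extends across the analytic set $Z\setminus Z^\circ$.
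\end{proof}

For $\theta\in\mathcal W\otimes\overline E$, define $\varphi_\theta\in L^2(\Gamma\backslash G)$ by $\varphi_\theta(\mathsf g)=\alpha(\mathsf g\theta)$. Let $\mathfrak g_\C$ act by right derivatives. The map $\theta\mapsto\varphi_\theta$ is $K$-equivariant, and holomorphy means that $\overline T$ kills $\varphi_\theta$. So $\varphi_\theta$ is finite under $K$ and under the centre of the enveloping algebra. By \cite[Theorem~1]{HC}, it equals its convolution with some function in $C_c^\infty(G)$. Hence all its derivatives are square-integrable, and we may integrate by parts.

\begin{lem}\label{notzero}
Let $w\neq0$ be the tensor attached to an admissible pair with $\dim T_0=2$ and $\dim V=3$. Then $\varphi_{w\otimes\eta}\ne0$ for some weight vector $\eta\in\overline E$.
\end{lem}

\begin{proof}
The tensors $w'\in\mathcal W$ with $\varphi_{w'\otimes\eta}=0$ for all $\eta$ form a $K_\C$-submodule. The adjoint form vanishes on the corresponding homogeneous subbundle, and this subbundle is constant in the trivialization given by Harish-Chandra coordinates. In the same trivialization, the tangent space of $\Delta$ and the space $V$ are constant along $\Delta$. So if $w$ belonged to this submodule, \eqref{adj} would give $\det\Theta=0$ on $\cX_\Delta$. This contradicts Proposition~\ref{nondeg}.
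\end{proof}

We now compare this with the restrictions imposed by unitarity. The first one is a vanishing argument of Bochner type.

\begin{prop}\label{crit}
Let $\gamma_1\ne\gamma_2$ be roots, and let $\omega_1,\omega_2,\omega_3\in E'$ be independent weight vectors killed by $v_{\gamma_1}$ and $v_{\gamma_2}$. For a root $\delta$, let $N_\delta$ be the number of indices $i$ with $v_\delta\omega_i\ne0$. Then
\[
N_\delta\le(\gamma_1+\gamma_2)(h_\delta)+1 .
\]
If $\bG$ is $\Q$-simple, the inequality is strict.
\end{prop}

\begin{proof}
Take $\varphi=\varphi_{w\otimes\eta}\neq0$ as in Lemma~\ref{notzero}. It is an eigenvector of $h_\delta$, with eigenvalue
\[
\nu\le(\gamma_1+\gamma_2)(h_\delta)-N_\delta+1.
\]
Since $\overline v_\delta\varphi=0$, we have
\[
\|v_\delta\varphi\|^2=-\langle\overline v_\delta v_\delta\varphi,\varphi\rangle=\langle h_\delta\varphi,\varphi\rangle=\nu\|\varphi\|^2 .
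\]
So $\nu\ge0$, which is the first assertion.

If equality holds in the statement, then $v_\delta\varphi=\overline v_\delta\varphi=0$. Thus $\varphi$ is invariant under a non-compact simple subgroup of $G$. When $\bG$ is $\Q$-simple, this subgroup acts ergodically on $\Gamma\backslash G$ by Moore's theorem \cite{Mr}, and $\varphi$ is constant. This is impossible, because the eigenvalue of $h_{\gamma_1}$ on $\varphi$ is at least $2$.
\end{proof}

\begin{prop}\label{ball}
If $D$ is a ball of dimension $k$, then $k\le5$.
\end{prop}

\begin{proof}
Suppose that $k\ge6$. The group $\bG$ is $\Q$-simple. Let $\gamma_j$ and $h_j$ be the root and coroot of $v_j$, so that $\gamma_i(h_j)=1$ for $i\ne j$.

Assume first that some $\Lambda^s$ with $2\le s\le(k+1)/2$ occurs in $H_\C$. Then $1\le s-1\le k-4$. So the space $b_3\wedge\Lambda^{s-1}\langle b_4,\dots,b_k\rangle$ contains three independent weight vectors. They are killed by $v_1,v_2$ and are all moved by $v_3$. This gives $N_{\gamma_3}=3=(\gamma_1+\gamma_2)(h_3)+1$, against Proposition~\ref{crit}.

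Assume now that only the standard representation, its dual and the trivial representation of $\mathrm{SU}(k,1)$ occur. Take $w=(v_1\wedge v_2)\otimes(b_3\wedge b_4\wedge b_5)$, and $\varphi=\varphi_{w\otimes\eta}\ne0$ as in Lemma~\ref{notzero}. We write a weight as the list of its values on $h_1,\dots,h_k$. The weight of $w$ is $(3,3,1,1,1,2,\dots,2)$. The weight of $\eta$ is zero, a unit vector, or $(1,\dots,1)$. All the weights of $\Lambda^2T\otimes\Lambda^3E\otimes\overline E$ have entries at most $4$.

The weight $\nu$ of $\varphi$ occurs in an irreducible $\mathrm U(k)$-module made of functions $\varphi_\theta$. This module is the lowest $K$-type of a unitary lowest weight module of $\mathfrak{su}(k,1)$. Let $\lambda_1\ge\dots\ge\lambda_k=c$ be its extreme weight. In our coordinates, the unitarity condition of \cite{EHW} for $\mathrm{SU}(k,1)$ reads
\[
\#\{j\mid\lambda_j>c\}\le c .
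\]
The entries of $\nu$ are at least $c$ and have the same sum as those of $\lambda$. Since $\lambda_1\le4$, we get
\[
\sum_j\nu_j\le ck+c(4-c),\qquad 0\le c\le\min_j\nu_j .
\]
If $\eta$ has weight $(1,\dots,1)$, then $c\le2$ and $3k-1\le2k+4$. Otherwise $c\le1$ and $2k-1\le k+3$. Both are impossible for $k\ge6$.
\end{proof}

\section{Main theorem}\label{s7}

We can now put the two cases together.

\begin{thm}\label{main}
Let $Z\subset\cA_p$ be a primitive totally geodesic subvariety generically contained in the Prym locus. Then $\dim Z\le210$. If $p\ge10$ and the general point of $Z$ comes from a curve $C$ with no $g^1_4$, then $\dim Z\le10$, and $\dim Z\le5$ if $Z$ is a ball quotient.
\end{thm}

\begin{proof}
We begin with the second assertion. We may choose the family $\cX\to B$ as in Section~\ref{s6}. Ball quotients are treated in Proposition~\ref{ball}. Suppose that $n\ge11$ and that $D$ is not a ball. In each case we contradict Proposition~\ref{crit}.

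\smallskip
\emph{Case 1: $D$ is irreducible.} Then $\bG$ is $\Q$-simple. For three of the types we use the following data.
\[
\begin{array}{l|c|c|c}
G_1&\gamma_1,\ \gamma_2&\text{weights of the }\omega_i&\delta\\ \hline
\mathrm{Sp}(2k,\R),\ k\ge5&2\epsilon_1,\ 2\epsilon_2&-\epsilon_3,\,-\epsilon_4,\,-\epsilon_5&\epsilon_3+\epsilon_4\\
\mathrm{SO}^*(2k),\ k\ge6&\epsilon_1+\epsilon_2,\ \epsilon_1+\epsilon_3&-\epsilon_4,\,-\epsilon_5,\,-\epsilon_6&\epsilon_4+\epsilon_5\\
\mathrm{SU}(k,l),\ k\ge2,\ l\ge4&\epsilon_1+\epsilon'_1,\ \epsilon_1+\epsilon'_2&-\epsilon_2,\,-\epsilon'_3,\,-\epsilon'_4&\epsilon_2+\epsilon'_3
\end{array}
\]
In each row $(\gamma_1+\gamma_2)(h_\delta)=0$ and $N_\delta=2$.

For $\mathrm{SO}(2,k)$ with $k\ge11$, take $\gamma_1=\epsilon_0+\epsilon_1$, $\gamma_2=\epsilon_0+\epsilon_2$ and $\delta=\epsilon_0-\epsilon_1$. There are at least four weights of $E$ in which $\epsilon_1$ and $\epsilon_2$ have a plus sign, and we choose three of them. Then $(\gamma_1+\gamma_2)(h_\delta)=1$ and $N_\delta=3$.

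\smallskip
\emph{Case 2: $D$ is reducible and $\bG$ is $\Q$-simple.} All the $r_a$ are equal to some $r$. We divide the factors into two sets, the first with $\sum r_a\ge3$ and the second of total dimension at least $2$. If $r\ge3$, the first set consists of one factor of smallest dimension. If $r=2$ or $r=1$, then \eqref{siegel} gives $m\ge4$ or $m\ge11$ respectively, and the second set consists of any two factors.

Take the $\omega_i$ from the first set, and $\gamma_1,\gamma_2$ from the second. Let $\delta$ be a root with $v_\delta\omega_1\ne0$. Then $(\gamma_1+\gamma_2)(h_\delta)=0$ and $N_\delta\ge1$, against the strict inequality.

\smallskip
\emph{Case 3: $\bG$ is not $\Q$-simple.} Let $D_a$ be a factor of smallest dimension, and take $\gamma_1,\gamma_2$ from the other factors. Consider a $\Q$-simple factor of $\bG$ not containing $G_a$. It acts on $E_a$ through a compact semisimple group commuting with $G_a$, and it has no invariants there because $Z$ is primitive. So every weight of $G_a$ in $E_a$ has multiplicity at least $2$.

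Moreover $r_a\ge3$. Otherwise $E_a$ would be the standard representation of $\mathrm{SU}(2)$, which has no non-zero invariant symmetric form, whereas each root vector of $D_a$ gives one. Choose independent weight vectors $\omega_1,\omega_2,\omega_3\in E_a$, the first two with the same weight for $G_a$. Let $\delta$ be a root of $D_a$ with $v_\delta\omega_1\ne0$. Then $(\gamma_1+\gamma_2)(h_\delta)=0$ and $N_\delta\ge2$. This proves the second assertion.

\smallskip
For the first assertion, note that $\dim\cA_p\le210$ when $p\le20$. For $p\ge21$, either the general curve $C$ of the family has a $g^1_4$ and Corollary~\ref{210} applies, or it has none and $\dim Z\le10$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cm}]
Let $Z$ be an irreducible component of the closure. It is special by the Andr\'e--Oort theorem \cite{Ts}. The Prym locus is constructible and meets $Z$ in a dense set, so $Z$ is generically contained in it. Some member of $Z$ is simple, hence so is the very general member.

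A $\Q$-simple factor of $\bG$ is normal in the generic Mumford--Tate group. Its invariants therefore form a proper sub-Hodge structure of $H$, which must be zero. Thus $Z$ is primitive, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
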